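\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Hc}{\dot H^{s_c}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sM}{\mathsf{M}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Focusing supercritical cubic NLS with bounded critical norm]{Scattering of radial focusing energy supercritical cubic NLS solutions with bounded critical norm}
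\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider radial solutions of the focusing cubic nonlinear Schr\"odinger equation in dimensions $d\geq 6$, and prove that a solution which stays bounded in the critical Sobolev space is global and scatters, whatever the size of the bound. In particular, the critical norm is unbounded at every finite time blow up. The proof rests on a monotonicity formula which holds for large data despite the focusing sign.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem for the focusing cubic NLS at the critical regularity,
\begin{equation}\label{nls}
\begin{cases}
iu_t+\Delta u=-|u|^2u,\\
u(0,x)=u_0\in \Hc(\R^d),\qquad s_c:=\frac{d-2}{2}.
\end{cases}
\end{equation}
Solutions with enough decay conserve the following two quantities:
\begin{itemize}
\item Mass: $M(u):=\int |u|^2\,dx$,
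\item Energy: $E(u):=\frac12\int|\nabla u|^2\,dx-\frac14\int|u|^4\,dx$.
\end{itemize}
We will use three symmetries. If $u$ is a solution, then so are its images under
\begin{enumerate}
\item Time translation: $u(t-t_0,x)$,
\item Time reversal: $\bar u(-t,x)$,
\item Scaling: $\lambda u(\lambda^2t,\lambda x)$, $\lambda>0$.
\end{enumerate}
Scaling preserves the $\Hc$ norm. When $d\geq5$ we have $s_c>1$, and the equation is called energy supercritical. Our standing assumption is
\begin{equation}\label{standing}
d\geq 6\quad\text{and}\quad u_0\text{ is radial}.
\end{equation}

\subsection{Main Results}
Our main result is the following.

\begin{thm}\label{main1}
Let $u$ be a solution to \eqref{nls} satisfying \eqref{standing}, with lifespan $(T^-,T^+)$. Assume that
\begin{equation}\label{bounded}
\sup_{0\le t<T^+}\|u(t)\|_{\Hc}\le A<\infty .
\end{equation}
Then $T^+=\infty$, and there is $u_+\in\Hc$ with $\|u(t)-e^{it\Delta}u_+\|_{\Hc}\to0$ as $t\to\infty$. Moreover,
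\[
\|u\|_{L^{d+2}([0,\infty)\times\R^d)}\le L(A),
\]
where $L(A)<\infty$ depends only on $A$ and $d$.
\end{thm}

It has two consequences.

\begin{cor}\label{main2}
Let $u$ be a solution to \eqref{nls} satisfying \eqref{standing}.
\begin{enumerate}
\item If $T^+<\infty$, then $\limsup_{t\to T^+}\|u(t)\|_{\Hc}=\infty$.
\item If $\{u(t):0\le t<T^+\}$ is precompact in $\Hc$ up to scaling, then $u\equiv0$. In particular, no nonzero radial solution in $\Hc$ is periodic or quasi-periodic in time.
\end{enumerate}
\end{cor}

\begin{rem}
For $d=4$ the theorem is false, as the stationary solution $(1+|x|^2/8)^{-1}$ shows. For $d\ge5$ there are smooth radial stationary solutions asymptotic to $\sqrt{d-3}\,|x|^{-1}$, see \cite{JL}. They miss $\Hc$ only by a logarithm.
\end{rem}

\begin{rem}\label{limits}
We do not treat $d=5$, other powers, or nonradial data, and we do not show that the upper limit in Corollary \ref{main2} is a limit. Remark \ref{why} explains where the power and the dimension are used.
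\end{rem}

\subsection{Background}
For a supercritical equation, no conservation law controls the critical norm. A basic question is whether growth of this norm is the only way in which scattering can fail.

For the defocusing NLS this question has been studied extensively, starting with Kenig and Merle \cite{KM2} for the cubic equation in $\R^3$. Killip and Visan \cite{KV} treated energy supercritical problems in dimensions $d\ge5$, among them the defocusing counterpart of \eqref{nls}. See \cite{MMZ}, \cite{Mu} for lower dimensions. The assumption on the critical norm cannot be dropped in general, even in the defocusing case \cite{MRRS}, \cite{BCGS}.

For the focusing NLS the answer depends on $s_c$. When $0<s_c<1$ there are solitary waves. Merle and Rapha\"el \cite{MR} proved in this range that the critical norm of a radial finite energy solution diverges at a finite blow up time. Their argument uses that the conserved energy becomes negligible at small scales, which fails when $s_c\geq1$. When $s_c=1$, blow up with bounded critical norm does occur \cite{Sch}, \cite{Kim}. When $s_c>1$, Merle, Rapha\"el and Rodnianski \cite{MRR} constructed, in large dimensions, blow up solutions which concentrate a stationary solution. Their critical norm grows only logarithmically. To our knowledge, it was not known for any focusing energy supercritical NLS whether such growth is necessary, even for radial solutions.

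The corresponding question has been answered for other focusing equations. For radial supercritical wave equations, Duyckaerts, Kenig and Merle \cite{DKM1} proved that boundedness of the critical norm implies scattering in dimension three, and Dodson and Lawrie \cite{DL} did so for the cubic equation in dimension five. These proofs use exterior energy estimates, and hence finite speed of propagation. For the supercritical heat equation, see \cite{MT}.

The difficulty in the Schr\"odinger case is to exclude a solution which stays compact for all time. Pohozaev's identity excludes standing waves. For a general compact solution, however, the virial identity only fixes the ratio of the time averages of the kinetic and potential energies. This is no contradiction.

Our approach is modelled on the work of Fan \cite{Fan} on the mass critical NLS, which builds on \cite{Dod} and \cite{DKM2}. Fan extracts a compact solution, and does not try to show that it has finite energy. Instead, a truncated virial identity selects a sequence of times along which the solution converges to a function of finite and nonpositive energy. The finite energy theory is then applied to this one function. We use the same device, with decay in place of regularity, and with a weighted second order functional $\cE$ in place of the energy. The main new point is the construction of $\cE$. It is a time derivative along the flow, up to a term with a favourable sign, and yet it is positive on every nonzero radial function on which it is defined.

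Several ingredients have antecedents. The functional $\sJ_a$ of Section \ref{secmono} is a weighted form of the third order conservation law of the one dimensional cubic NLS \cite{ZS}. Its weight is the one in the generalized Pohozaev identities of \cite{Ya}, \cite{SW}. Tao's monotonicity formula for generalized KdV \cite{T1} also plays an energy flux against a mass flux. The use of averaged Morawetz identities to gain spatial decay goes back to \cite{T3}. The proof of finite mass in Section \ref{seccascade} follows \cite{KV} and uses the double Duhamel argument of \cite{T2}.

\subsection{Notation}
We write $F(u)=|u|^2u$ and $\|f\|_p=\|f\|_{L^p(\R^d)}$. The symbols $\|f\|$ and $\langle f,g\rangle$, without subscript, denote the norm and the inner product of $\Hc$. Implicit constants may depend on $d$. In Sections \ref{secsecond}--\ref{secselect} they may also depend on the solution under study.

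Fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For dyadic $K$, let $P_{\le K}$ be the Fourier multiplier $\chi(|\xi|/K)$, and let $P_K=P_{\le K}-P_{\le K/2}$.

Put $p_0=2(d+2)/d$. For a time interval $I$, with all spacetime norms taken over $I\times\R^d$, we set
\begin{align*}
\|u\|_{S(I)}&=\|u\|_{L^{d+2}_{t,x}},&
\|u\|_{Y(I)}&=\|u\|_{S(I)}+\||\nabla|^{s_c}u\|_{L^{p_0}_{t,x}},\\
\|u\|_{X(I)}&=\|u\|_{Y(I)}+\|u\|_{L^\infty_t\Hc},&
\|G\|_{Y'(I)}&=\||\nabla|^{s_c}G\|_{L^{p_0'}_{t,x}}.
\end{align*}

\section{Preliminary}

\subsection{Local well posedness and stability}
The Strichartz estimates give
\[
\|u\|_{X(I)}\lesssim\|u(t_0)\|+\|(i\partial_t+\Delta)u\|_{Y'(I)},\qquad t_0\in I,
\]
and the fractional Leibniz rule gives
\begin{equation}\label{trilinear}
\|u_1u_2u_3\|_{Y'}\lesssim\sum_{\{i,j,k\}=\{1,2,3\}}\|u_i\|_Y\|u_j\|_S\|u_k\|_S .
\end{equation}
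A solution is a function in $C_t\Hc$ which has finite $Y$ norm on compact intervals and satisfies Duhamel's formula. The next proposition collects the standard consequences of these two estimates, in which the sign of the nonlinearity plays no role. See \cite{CW}, \cite{Caz}, \cite{KV}.

\begin{prop}\label{local}
\begin{enumerate}
\item For $t_0\in[-\infty,\infty]$ and $\phi\in\Hc$ there is a unique maximal solution, with finite $Y$ norm near $t_0$, such that $e^{-it\Delta}u(t)\to\phi$ as $t\to t_0$. It is radial if $\phi$ is.
\item If $t_0\in I$, $\|u(t_0)\|\le A$ and $\|u\|_{S(I)}\le L$, then $\|u\|_{X(I)}\le C(A,L)$, and $e^{-it\Delta}u(t)$ has limits in $\Hc$ at the endpoints of $I$. In particular, the $S$ norm diverges at a finite endpoint of the lifespan.
\item For every $A$ there is $\delta>0$ with the following property. If $t_0\in I$, $\|u(t_0)\|\le A$ and $\|e^{i(t-t_0)\Delta}u(t_0)\|_{S(I)}\le\delta$, then $u$ exists on $I$ and $\|u\|_{S(I)}\le1$. If $\|u(t_0)\|$ is small enough, then $u$ is global, $\|u\|_{S(\R)}\le 1$, and $\sup_t\|u(t)\|\le2\|u(t_0)\|$.
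\item Data in $H^\sigma$, $\sigma\ge s_c$, give solutions in $C_tH^\sigma$ on the same lifespan. These conserve mass and depend continuously on the data in $H^\sigma$.
\item Suppose that $\tilde u_n$ is bounded in $X(I_n)$, that $\|(i\partial_t+\Delta)\tilde u_n+F(\tilde u_n)\|_{Y'(I_n)}\to0$, and that $\|u_n(t_n)-\tilde u_n(t_n)\|\to0$ for some solutions $u_n$ and some $t_n\in I_n$. Then $u_n$ exists on $I_n$ for large $n$, and $\|u_n-\tilde u_n\|_{X(I_n)}\to0$.
\end{enumerate}
\end{prop}

We also use local smoothing \cite{CS}, transferred to the Duhamel term by the Christ--Kiselev lemma \cite{CK}. For a solution $u$ with $\|u\|_{X(I)}\le A$ and for $\zeta\in C_c^\infty(\R^{1+d})$, it gives
\begin{equation}\label{smoothing}
\|\zeta u\|_{L^2(I;H^{s_c+1/2})}\le C(\zeta,A).
\end{equation}

\subsection{Radial functions and concentration compactness}
We have $\|f\|_d\lesssim\|f\|$. For radial $f$ we also have, see \cite{CO},
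\begin{equation}\label{radial}
|f(x)|\lesssim|x|^{-1}\|f\|,\qquad |f(x)|\lesssim|x|^{-\frac{d-1}2}\|f\|_2^{1/2}\|\nabla f\|_2^{1/2}.
\end{equation}

\begin{lem}\label{inverse}
Let $f_n$ be radial and bounded in $\Hc$, with $\inf_n\|e^{it\Delta}f_n\|_{S(\R)}>0$. After rescaling $f_n$ and passing to a subsequence, there are $\tau_n\in\R$ such that $e^{i\tau_n\Delta}f_n\rightharpoonup\phi\ne0$ in $\Hc$.
\end{lem}

\begin{proof}
Let $g=e^{it\Delta}f_n$ and $\beta_n=\sup_KK^{-1}\|P_Kg\|_{L^\infty_{t,x}}$. Let $G$ be the spatial maximal function of $|\nabla|^{s_c}g$. Then $|P_Kg|\lesssim\min(K\beta_n,K^{-s_c}G)$, and summing in $K$ gives $|g|\lesssim\beta_n^{1-2/d}G^{2/d}$. Hence $\|g\|_S\lesssim\beta_n^{1-2/d}\|f_n\|^{2/d}$, so $\beta_n\gtrsim1$. After rescaling, $|P_1e^{i\tau_n\Delta}f_n(x_n)|\gtrsim1$ for some $\tau_n$ and $x_n$. By \eqref{radial} the points $x_n$ are bounded. Thus no weak limit of $e^{i\tau_n\Delta}f_n$ is zero.
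\end{proof}

\subsection{A frequency localized product estimate}
Since $P_KF(P_{\le K/16}u)=0$, H\"older's inequality gives
\begin{equation}\label{product}
\|P_KF(u)\|_\ell\lesssim\|u\|_p^2\sum_{K'\ge K/8}\|P_{K'}u\|_2,\qquad p\ge4,\quad \frac1\ell=\frac12+\frac2p .
\end{equation}

\section{A monotonicity formula}\label{secmono}

In this section and in Section \ref{secselect}, integrals are over $(0,\infty)$ with respect to $dr$, a prime denotes $\partial_r$, and $(g_1,g_2)=\Re\int g_1\bar g_2$. Put
\[
\gamma=\frac{d-1}3,\qquad h=\frac{(d-1)(d-3)}4=\frac{9\gamma^2-6\gamma}{4},\qquad b=r^{1-d}=r^{-3\gamma}.
\]
To a radial $f\in H^{s_c}$ we associate
\begin{gather*}
U=r^{\frac{d-1}2}f,\qquad \rho=|U|^2,\qquad j=\Im(\bar UU'),\\
V=b\rho-\frac h{r^2},\qquad q=U''+VU,\qquad \nu=\Re(\bar Uq).
\end{gather*}
Since $s_c\ge2$, the Hardy and Rellich inequalities and \eqref{radial} show that
\begin{equation}\label{basic}
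U,\ U',\ U/r^2,\ U'/r,\ q\in L^2(dr),\qquad r^2b\rho=r^2|f|^2\in L^\infty .
\end{equation}
These functions depend continuously on $f\in H^{s_c}$, and they are bounded when $f$ is. For $f=u(t)$, equation \eqref{nls} reads $U_t=iq$. It implies $\rho_t=-2j'$.

\subsection{Two flux identities}
Call smooth real weights $a,c$ on $(0,\infty)$ \emph{admissible} if $a=r^\gamma$ and $c=r^{\gamma-2}$ near $0$, and both are constant near infinity. Define
\[
\sM_c=\int cj,\qquad \sJ_a=\big(iq,\ aU'-\tfrac12a'U\big)+\frac12\int ab\rho j .
\]
The first is the usual Morawetz action. The leading part of the second is a weighted energy flux.

\begin{lem}\label{flux}
Let $u$ be a radial solution in $H^{s_c}$, and let $a,c$ be admissible. Then
\begin{align}
\frac d{dt}\sM_c&=-(q,2cU'+c'U)\label{mor1}\\
&=\int 2c'|U'|^2+\Big(\frac{2hc}{r^3}-\frac{c'''}2\Big)\rho+\frac12(cb'-c'b)\rho^2,\label{mor2}\\
\frac d{dt}\sJ_a&=-2\int a'|q|^2+2\int(ab)'j^2+\int\varphi_a\nu,\label{third}
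\end{align}
where
\[
\varphi_a=\frac{a'''}2-\frac{2ha'}{r^2}+\frac{2ha}{r^3}+\frac12(3a'b+ab')\rho .
\]
The functionals $\sM_c$, $\sJ_a$ and all the right sides are continuous on radial $H^{s_c}$.
\end{lem}

\begin{proof}
Continuity follows from \eqref{basic} and $\gamma>1$. By Proposition \ref{local}(4) we may therefore assume that $u(t)\in H^\sigma$ for all $\sigma$. The boundary terms at $r=0$ are then $O(r^{\gamma+d-5})$, and they vanish.

From $U_t=iq$ we get
\begin{equation}\label{jt}
j_t=\nu'-2\Re(\bar qU'),
\end{equation}
which gives \eqref{mor1}. Inserting $q=U''+VU$ and integrating by parts turns \eqref{mor1} into $\int2c'|U'|^2-\frac12c'''\rho+cV'\rho$. This equals \eqref{mor2}.

For \eqref{third}, let $H=\partial_r^2+V$ and $D=a\partial_r-\frac12a'$. Then $q=HU$ and $U_{tt}=-Hq+iV_tU$. Hence
\[
\frac d{dt}(U_t,DU)=-(q,HDU)+(iV_tU,DU)+(q,Dq)=-(q,[H,D]U)+\int aV_tj .
\]
The commutator is
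\[
[H,D]U=2a'U''-\big(\tfrac12a'''+aV'\big)U=2a'q-\big(2a'V+aV'+\tfrac12a'''\big)U .
\]
Since $V_t=b\rho_t$, we obtain
\begin{equation}\label{part1}
\frac d{dt}(U_t,DU)=-2\int a'|q|^2+\int\big(2a'V+aV'+\tfrac12a'''\big)\nu+\int ab\rho_tj .
\end{equation}
Next, $\bar qU=\nu+\frac i2\rho_t$ and $\bar UU'=\frac12\rho'+ij$. Multiplying these gives $2\rho\Re(\bar qU')=\nu\rho'-\rho_tj$. So by \eqref{jt}, $(\rho j)_t=\rho\nu'-\nu\rho'+2\rho_tj$, and
\begin{equation}\label{part2}
\frac d{dt}\,\frac12\int ab\rho j=\int ab\rho_tj-\int\Big(\frac12(ab)'\rho+ab\rho'\Big)\nu .
\end{equation}
Add \eqref{part1} and \eqref{part2}. The terms $ab\rho'\nu$ cancel, and the remaining coefficient of $\nu$ is $\varphi_a$. Finally, $2\int ab\rho_tj=-2\int ab(j^2)'=2\int(ab)'j^2$.
\end{proof}

For the weight $a=r^\gamma$ we have $3a'b+ab'=0$. This is the reason for our choice of $\gamma$. In this case
\begin{equation}\label{kappa}
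\varphi_a=-2\gamma\kappa\, r^{\gamma-3},\qquad \kappa:=(\gamma-1)(2\gamma-1).
\end{equation}
We also record the integration by parts
\begin{equation}\label{nuparts}
\int\varphi\nu=\int-\varphi|U'|^2-\varphi'\Re(\bar UU')+\varphi V\rho .
\end{equation}

\subsection{Positivity}
Let $\Lambda U=rU'+\frac{\gamma-4}2U$. Define, with values in $[0,\infty]$,
\[
\cA=\int r^{\gamma-5}\rho,\quad \cB=\int r^{\gamma-5}|\Lambda U|^2,\quad \cC=\int r^{\gamma-3}b\rho^2,\quad \cP=\int r^{\gamma-1}|q|^2 .
\]
By \eqref{basic} these integrals converge at $r=0$, and $\cC\lesssim\|f\|^2\cA$. Suppose that $\cA+\cB<\infty$. An integration by parts gives
\begin{equation}\label{orth}
\int r^{\gamma-5}\Re(\bar U\Lambda U)=0,\qquad \int r^{\gamma-3}|U'|^2=\cB+\frac{(\gamma-4)^2}4\cA .
\end{equation}
Use \eqref{orth} and $h-\frac14(\gamma-2)(\gamma-4)=2(\gamma^2-1)$. The right side of \eqref{nuparts} with $\varphi=r^{\gamma-3}$ then equals
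\[
\cN:=\cC-\cB-2(\gamma^2-1)\cA,
\]
and the expression \eqref{mor2} with $c=r^{\gamma-2}$ equals
\[
\cM:=2(\gamma-2)\cB+4(\gamma^2-1)\cA-(2\gamma-1)\cC .
\]
When $\cP$ is finite as well, we define
\[
\cE:=\cP+\kappa\cN-(\gamma-2)\cM .
\]
For a rapidly decaying solution, Lemma \ref{flux} and \eqref{kappa} give
\[
-\frac d{dt}\Big(\frac1{2\gamma}\sJ_{r^\gamma}+(\gamma-2)\sM_{r^{\gamma-2}}\Big)=\cE+2\int r^{-2\gamma-1}j^2 .
\]
By the next proposition, this is a monotonicity formula.

\begin{prop}\label{positive}
Let $f\in H^{s_c}$ be radial, with $\cA+\cB+\cP<\infty$. Then
\begin{equation}\label{sos}
\begin{split}
\cE={}&\int r^{\gamma-5}\big|r^2q+\gamma(2\gamma-3)U-\Lambda U\big|^2\\
&+(3\gamma-4)\cB+(2\gamma-3)(\gamma^2-2\gamma+2)\cA .
\end{split}
\end{equation}
In particular, if $d\ge6$ and $\cE(f)\le0$, then $f=0$.
\end{prop}

\begin{proof}
Take $\varphi=r^{\gamma-3}\chi(r/R)$ in \eqref{nuparts}, take $c=r^{\gamma-2}\chi(r/R)$ in the equality of \eqref{mor1} and \eqref{mor2}, and let $R\to\infty$. Since $2rU'+(\gamma-2)U=2\Lambda U+2U$, dominated convergence gives
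\[
\int r^{\gamma-3}\Re(\bar qU)=\cN,\qquad -2\int r^{\gamma-3}\Re(\bar q\Lambda U)=\cM+2\cN .
\]
Let $\theta=\gamma(2\gamma-3)$, so that $\theta+1=\kappa$. Let $\Sigma$ be the integral in \eqref{sos}. Expanding the square and using \eqref{orth},
\[
\Sigma=\cP+\theta^2\cA+\cB+2\kappa\cN+\cM .
\]
Eliminating $\cC$ from the definitions of $\cN$ and $\cM$ gives
\[
(2\gamma-1)\cN+\cM=-3\cB-2(2\gamma-3)(\gamma^2-1)\cA .
\]
Therefore
\begin{align*}
\cE-\Sigma&=-\theta^2\cA-\cB-(\gamma-1)\big((2\gamma-1)\cN+\cM\big)\\
&=(3\gamma-4)\cB+(2\gamma-3)\big(2(\gamma+1)(\gamma-1)^2-\gamma^2(2\gamma-3)\big)\cA .
\end{align*}
The last bracket equals $\gamma^2-2\gamma+2$, which proves \eqref{sos}. If $d\ge6$, then $\gamma\ge5/3$, and both coefficients are positive.
\end{proof}

\begin{rem}\label{why}
The cubic power is used in the last line of the proof of Lemma \ref{flux}. Only for this power is $V_tj$ a function of $r$ times $(j^2)'$. For $d=5$ the coefficient of $\cA$ in \eqref{sos} is negative. This reflects a real obstruction: when $d=5$, the integrals $\cA$ and $\cB$ converge for the slowly decaying stationary solutions, and $\cE$ vanishes on them.
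\end{rem}

\section{An overview of the proof of Theorem \ref{main1}}

\subsection{Introduction}
Define
\[
L(A)=\sup\big\{\|u\|_{S(I)}\big\},\qquad A_c=\sup\{A: L(A)<\infty\},
\]
where the first supremum is over radial solutions $u$ on compact intervals $I$ with $\sup_I\|u(t)\|\le A$. The function $L$ is nondecreasing, and $A_c>0$ by the small data theory. We must show that $A_c=\infty$. From now on we assume that
\[
A_c<\infty .
\]
Steps 1--3 follow the method of Kenig and Merle \cite{KM1}, and produce a solution with compact orbit. The analogous statements in \cite{KV} are made for the defocusing sign, so we give complete proofs. Step 4 is the selection argument.

For $f\ne0$, let the frequency scale $N(f)>0$ be the unique number with $\|e^{\Delta/N(f)^2}f\|=\frac12\|f\|$. It is continuous in $f$, and $N(\lambda f(\lambda\,\cdot))=\lambda N(f)$. We write $N(t)=N(u(t))$.

\subsection{Step 1: First extraction}
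Let $\cK$ be the set of radial data whose maximal solution satisfies $\sup_t\|u(t)\|\le A_c$ and has infinite $S$ norm in both time directions. This set is invariant under the flow, scaling and conjugation, and $0\notin\cK$.

\begin{lem}\label{first}
The set $\cK_1=\{f\in\cK:N(f)=1\}$ is nonempty and compact in $\Hc$. If $u(0)\in\cK$, then
\begin{equation}\label{nowaste}
e^{-it\Delta}u(t)\rightharpoonup0\quad\text{in }\Hc\text{ as }t\to T^\pm .
\end{equation}
\end{lem}

See Section \ref{secfirst} for the proof.

\subsection{Step 2: Second extraction}
We next pass to a solution whose frequency scale is bounded below.

\begin{lem}\label{second}
Every solution with data in $\cK$ is global. There is one for which $N(t)\ge\frac12$ for all $t\in\R$.
\end{lem}

See Section \ref{secsecond} for the proof.

\subsection{Step 3: No cascade}
Conservation of mass prevents this solution from moving to high frequencies.

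\begin{lem}\label{cascade}
Let $u(0)\in\cK$ and $\inf_\R N(t)>0$. Then the orbit $\{u(t):t\in\R\}$ has compact closure $\Omega$ in the inhomogeneous space $H^{s_c}$, and $0\notin\Omega$.
\end{lem}

See Section \ref{seccascade} for the proof.

\subsection{Step 4: Selection of times}
We do not know that $\cE(u(t))$ is defined at any time, because its weights grow at infinity. It is enough to find one limit point at which it is defined and has the wrong sign.

\begin{lem}\label{select}
Let $u$ be a global radial solution whose orbit has compact closure $\Omega$ in $H^{s_c}$. Then there are times $t_n$ such that $u(t_n)\to f$ in $H^{s_c}$, where
\[
\cA(f)+\cB(f)+\cP(f)<\infty\qquad\text{and}\qquad\cE(f)\le0 .
\]
\end{lem}

See Section \ref{secselect} for the proof. Together with Proposition \ref{positive}, this gives the contradiction, as we record in Section \ref{secend}.

\section{Proof of Lemma \ref{first}}\label{secfirst}

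Consider radial solutions $u_n$ on compact intervals $I_n$, and times $t_n\in I_n$, such that
\begin{equation}\label{critical}
\begin{gathered}
\limsup_{n\to\infty}\ \sup_{I_n}\|u_n(t)\|\le A_c,\\
\|u_n\|_{S(I_n\cap(-\infty,t_n])}\to\infty,\qquad\|u_n\|_{S(I_n\cap[t_n,\infty))}\to\infty .
\end{gathered}
\end{equation}

\begin{lem}\label{PS}
Assume \eqref{critical} and $e^{-it_n\Delta}u_n(t_n)\rightharpoonup\phi\ne0$. Then $t_n$ is bounded, and the convergence is strong.
\end{lem}

\begin{proof}
We may assume that $t_n\to t_\infty\in[-\infty,\infty]$. Let $w_n=u_n(t_n)-e^{it_n\Delta}\phi$. It suffices to prove that $w_n\to0$. Indeed, if then $t_\infty=\pm\infty$, the free evolution of $u_n(t_n)$ would be small in $S$ on one side of $t_n$. This contradicts \eqref{critical} and Proposition \ref{local}(3).

Suppose that $\inf_n\|w_n\|>0$ along a subsequence. Let $\Phi$ be the solution with $e^{-it\Delta}\Phi(t)\to\phi$ as $t\to t_\infty$, and let $v_n$ be the solution with $v_n(t_n)=w_n$. By the small data theory there is $\delta\in(0,A_c)$ such that $\|\Phi(t)\|\ge\delta$ and $\|v_n(t)\|\ge\delta$ on the whole lifespans. Let
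\[
A_1=(A_c^2-\delta^2/2)^{1/2},\qquad L_1=L(A_1)<\infty .
\]
Let $J_n=[t_n,T_n]\subset I_n$ be the largest interval on which $\Phi$ and $v_n$ both exist and have $S$ norm at most $L_1+1$. Both are bounded in $X(J_n)$. Moreover, $\Phi$ has finite $X$ norm on a fixed interval $J$ containing $J_n$ for all large $n$. We claim that
\begin{equation}\label{decouple}
\sup_{J_n}|\langle\Phi(t),v_n(t)\rangle|\to0,\qquad\|F(\Phi+v_n)-F(\Phi)-F(v_n)\|_{Y'(J_n)}\to0 .
\end{equation}

Assume this for now. By stability, $\|u_n-\Phi-v_n\|_{X(J_n)}\to0$. Hence
\[
\|\Phi(t)\|^2+\|v_n(t)\|^2\le A_c^2+o(1)\quad\text{uniformly on }J_n .
\]
For large $n$, both norms are therefore at most $A_1$ on $J_n$, and both $S(J_n)$ norms are at most $L_1$. By maximality, $J_n=I_n\cap[t_n,\infty)$. But $\|u_n\|_{S(J_n)}$ is bounded, which contradicts \eqref{critical}.

We now prove \eqref{decouple}. Let $f_n(t)=e^{-it\Delta}v_n(t)$ on $J_n$, extended by constants to $[-\infty,\infty]$. By Duhamel's formula and \eqref{trilinear}, for $\psi\in\Hc$,
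\[
|\langle f_n(t_2)-f_n(t_1),\psi\rangle|\lesssim\|e^{it\Delta}\psi\|_{Y([t_1,t_2])} .
\]
So $f_n$ is weakly equicontinuous on $[-\infty,\infty]$. A subsequence converges weakly, uniformly in $t$, to some $f$, and $f(t_\infty)=0$. We may assume that $J_n$ tends to an interval $J_\infty$, outside of which $f$ is locally constant.

By Rellich's theorem, $1_{J_n}v_n$ converges in $L^2_{\rm loc}(\R^{1+d})$ to $v=1_{J_\infty}e^{it\Delta}f$. It also converges in $L^3_{\rm loc}$, since it is bounded in $L^{d+2}$. Thus $1_{J_n}F(v_n)\rightharpoonup F(v)$ in $Y'$. It follows that $v$ is a solution on $J_\infty$, with finite $X$ norm and zero data at $t_\infty$. By uniqueness, $f\equiv0$. The set $\{e^{-it\Delta}\Phi(t):t\in J\}$ is precompact by Proposition \ref{local}(2), so the first limit in \eqref{decouple} follows.

The second expression in \eqref{decouple} is a sum of products $\Phi v_nz$ with $z\in\{\Phi,v_n\}$, up to conjugation of the factors. By \eqref{trilinear} and density in $Y$, we may replace the first factor by some $\zeta\in C_c^\infty(\R^{1+d})$. The Leibniz rule gives, on $J_n$,
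\[
\|\zeta v_nz\|_{Y'}\lesssim\|\zeta v_n\|_{L^2_t\Hc}\|z\|_S+\|\zeta v_n\|_{L^{(d+2)/2}_{t,x}}\|z\|_Y .
\]
We know that $\zeta v_n\to0$ in $L^2_{t,x}$. Interpolating with \eqref{smoothing} and with the bound in $L^{d+2}_{t,x}$ shows that both terms tend to zero.
\end{proof}

\begin{proof}[Proof of Lemma \ref{first}]
Assume \eqref{critical} with $t_n=0$. By Proposition \ref{local}(3), Lemma \ref{inverse} applies to $u_n(0)$. Apply Lemma \ref{PS} to the rescaled solutions $u_n(\cdot+\tau_n)$ at the times $-\tau_n$. We find that, after rescaling and along a subsequence, $u_n(0)$ converges in $\Hc$ to some $f$.

Let $u$ be the solution with data $f$. If $u$ had finite $S$ norm in one time direction, then by stability $u_n$ would have bounded $S$ norm in that direction, contrary to \eqref{critical}. Likewise, every compact subinterval of the lifespan of $u$ lies in $I_n$ for large $n$, and $u_n\to u$ on it. So $\sup_t\|u(t)\|\le A_c$, and $f\in\cK$.

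Sequences satisfying \eqref{critical} exist because $L(A_c+1/n)=\infty$. Hence $\cK$, and so $\cK_1$, is nonempty. Any sequence in $\cK_1$ also gives rise to \eqref{critical}, on suitable intervals $I_n$. By the continuity of $N$, the scaling factors then converge in $(0,\infty)$. Hence $\cK_1$ is compact.

Finally, suppose that $u(0)\in\cK$ and $e^{-it_n\Delta}u(t_n)\rightharpoonup\phi\ne0$ with $t_n\to T^+$. By Lemma \ref{PS}, $T^+$ is finite and $u(t_n)$ converges in $\Hc$. Then $u$ extends beyond $T^+$, which is impossible. The same argument applies to $T^-$.
\end{proof}

\section{Proof of Lemma \ref{second}}\label{secsecond}

Let $u(0)\in\cK$. By \eqref{nowaste}, for each dyadic $K$,
\begin{equation}\label{duhamel}
P_Ku(t)=-i\lim_{T\to T^\pm}\int_t^Te^{i(t-t')\Delta}P_KF(u(t'))\,dt'\quad\text{weakly in }L^2 .
\end{equation}
Suppose that $T^+<\infty$. Fix $t$, and put $\tau=T^+-t$ and $m(K)=\sup_{t\le t'<T^+}\|P_Ku(t')\|_2$. By \eqref{duhamel}, Bernstein's inequality, and \eqref{product} with $p=d$,
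\[
m(K)\lesssim\tau K^2\sum_{K'\ge K/8}m(K') .
\]
Consider the bound
\begin{equation}\label{Hsigma}
m(K)\lesssim\tau^{(s_c-\sigma)/2}K^{-\sigma}\quad\text{for all }K .
\end{equation}
It holds for $\sigma=s_c$. If it holds for some $\sigma>0$, then it holds for $\sigma-2$, and by taking geometric means for all exponents in between. After finitely many steps we reach $\sigma=-1$. Summing \eqref{Hsigma} with $\sigma=-1$ for $K\le\tau^{-1/2}$, and with $\sigma=s_c$ for $K>\tau^{-1/2}$, we get
\[
\|u(t)\|_2\lesssim(T^+-t)^{s_c/2}.
\]
Conservation of mass gives $u\equiv0$, a contradiction. By time reversal, $u$ is global.

Fix $R>0$. By the compactness of $\cK_1$ and continuous dependence, there is $C_R$ such that
\begin{equation}\label{constancy}
N(t')\le C_RN(t)\quad\text{whenever }|t'-t|\le RN(t)^{-2}.
\end{equation}
We claim that there is a time $t_R$ such that $N(t)\ge\frac12N(t_R)$ whenever $|t-t_R|\le RN(t_R)^{-2}$. Otherwise we could choose $t_0,t_1,\dots$ with
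\[
|t_{k+1}-t_k|\le RN(t_k)^{-2},\qquad N(t_{k+1})<\tfrac12N(t_k).
\]
Summing a geometric series gives $|t_k-t_0|\le RN(t_k)^{-2}$. Then \eqref{constancy} yields $N(t_0)\le C_R2^{-k}N(t_0)$ for every $k$, which is absurd.

Now rescale $u(t_R)$ into $\cK_1$, and take a limit along a sequence $R\to\infty$. By continuous dependence, the solution starting from this limit satisfies $N(t)\ge\frac12$ on $\R$. \qed

\section{Proof of Lemma \ref{cascade}}\label{seccascade}

Let $m(K)=\sup_{t\in\R}\|P_Ku(t)\|_2$ and $e(K)=K^{s_c}m(K)$. The function $e$ is bounded. Since $\cK_1$ is compact and $\inf N>0$, we have $e(K)\to0$ as $K\to0$.

\subsection{A bound in $L^p$ with $p<d$}
Define
\[
y(K)=K^{-1/2}\sup_t\|P_Ku(t)\|_{2d},\qquad \tilde y(K)=\sup_{K'\le K}y(K').
\]
By Bernstein's inequality, $y\lesssim e$, so $\tilde y$ is bounded. Let $\frac1\ell=\frac12+\frac3{2d}$. The dispersive estimate and Bernstein's inequality give
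\[
\|e^{it\Delta}P_Kg\|_{2d}\lesssim K^{s_c-1}\|e^{it\Delta}P_Kg\|_{\ell'}\lesssim K^{s_c-1}\min(K^2,|t|^{-1})^{3/2}\|P_Kg\|_\ell .
\]
So by \eqref{duhamel},
\[
y(K)\lesssim K^{s_c-1/2}\sup_t\|P_KF(u(t))\|_\ell .
\]
Write $F(u)$ as the telescoping sum of the terms $F(P_{\le K'}u)-F(P_{\le K'/2}u)$. The projection $P_K$ annihilates those with $K'\le K/16$. By H\"older's inequality, each term is bounded in $L^\ell$ by a constant times
\[
\|P_{K'}u\|_2\,\|u\|_d\sum_{K''\le K'}\|P_{K''}u\|_{2d}\lesssim(K')^{1/2-s_c}e(K')\tilde y(K') .
\]
Since $s_c-\frac12\ge\frac32$, we obtain
\[
y(K)\lesssim\sum_{K'\ge K/8}\Big(\frac K{K'}\Big)^{3/2}e(K')\tilde y(K') .
\]
Given $\varepsilon>0$, choose $K_0$ so that $e\le\varepsilon$ on $(0,K_0]$. For $K\le K_0$ it follows that
\[
\tilde y(K)\le C\varepsilon\tilde y(K)+C\varepsilon\sum_{K<K'\le K_0}\Big(\frac K{K'}\Big)^{3/2}\tilde y(K')+C\Big(\frac K{K_0}\Big)^{3/2},
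\]
with $C$ independent of $\varepsilon$. If $C\varepsilon\le\frac1{12}$, downward induction on $K$ gives $\tilde y(K)\le2CK/K_0$. Thus $\|P_Ku\|_{2d}\lesssim K^{3/2}$ for $K\le1$.

Interpolating with $\|P_Ku\|_2\lesssim K^{-s_c}$ gives $\|P_Ku\|_d\lesssim K^{(d-2)/(d-1)}$ for $K\le1$. The same interpolation gives a positive power of $K$ in $L^p$ when $p<d$ is close to $d$. For $K\ge1$, Bernstein's inequality gives $\|P_Ku\|_p\lesssim K^{1-d/p}$. Summing in $K$, we conclude that
\begin{equation}\label{Lp}
\sup_t\|u(t)\|_p<\infty\quad\text{for some }p\in(4,d).
\end{equation}

\subsection{Finite mass}
Fix $p$ as in \eqref{Lp}. Let now $\frac1\ell=\frac12+\frac2p$, and put $\epsilon=\frac{2d}p-2>0$. Pair the forward and backward formulas in \eqref{duhamel}, taking one weak limit after the other. The dispersive estimate gives
\begin{align*}
m(K)^2&\lesssim\int_0^\infty\!\!\int_0^\infty\min\big(K^2,(t+t')^{-1}\big)^{2+\epsilon}\,dt\,dt'\ \sup_t\|P_KF(u(t))\|_\ell^2\\
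&\lesssim K^{2\epsilon}\sup_t\|P_KF(u(t))\|_\ell^2 .
\end{align*}
By \eqref{product} and \eqref{Lp},
\[
m(K)\lesssim K^\epsilon\sum_{K'\ge K/8}m(K').
\]
Hence a bound $m(K)\lesssim K^{-\sigma}$ for $K\le1$, with $\sigma>0$, improves to $m(K)\lesssim K^{\epsilon-\sigma}$. Starting from $\sigma=s_c$, after finitely many steps we obtain $m(K)\lesssim K^{\epsilon/2}$ for $K\le1$. Therefore
\begin{equation}\label{summable}
\sum_Km(K)<\infty .
\end{equation}
In particular, $u$ has finite mass, which is conserved and nonzero.

If $N(t_n)\to\infty$, then $\|P_Ku(t_n)\|_2\to0$ for each $K$, by the compactness of $\cK_1$. By \eqref{summable} the mass would vanish. So $N$ is bounded above and below, and the orbit is precompact in $\Hc$. By \eqref{summable} it is also precompact in $L^2$. All elements of $\Omega$ have the same nonzero mass. \qed

\section{Proof of Lemma \ref{select}}\label{secselect}

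\subsection{Time averages}
The probability measures $\frac1T\int_0^T\delta_{u(t)}\,dt$ live on the compact set $\Omega$. Let $\mu$ be a weak limit of them along a sequence $T\to\infty$, and write $\EE$ for integration against $\mu$. For admissible weights, $\sM_c$ and $\sJ_a$ are bounded on $\Omega$, and their time derivatives are continuous functions on $\Omega$. Hence
\begin{equation}\label{meanzero}
\text{the expressions \eqref{mor2} and \eqref{third} have $\mu$-mean zero.}
\end{equation}
We will remove the truncation of the weights in three stages.

\subsection{Decay on average}
We first show that
\begin{equation}\label{decay}
\EE(\cA+\cB)<\infty .
\end{equation}
If $\gamma\le3$, this follows from \eqref{basic}. Let $\gamma>3$. For $R\ge1$ and a small $\eta>0$, put
\[
k(r)=(\gamma-2)\,\chi\Big(1+\eta\log\frac rR\Big),\qquad c(r)=\exp\int_1^r\frac{k(r')}{r'}\,dr' .
\]
Then $c$ is admissible and nondecreasing, and $c=r^{\gamma-2}$ for $r\le R$. Moreover, uniformly in $R$,
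\[
rc'=kc,\qquad r^3c'''=\big(k(k-1)(k-2)+O(\eta)\big)c .
\]
Completing the square and integrating by parts,
\[
\int2c'|U'|^2=\int2c'\Big|U'+\frac{k-2}{2r}U\Big|^2+\int\Big(\frac{k(k-2)^2}2+O(\eta)\Big)\frac{c\rho}{r^3}.
\]
Thus \eqref{mor2} equals
\[
\int2c'\Big|U'+\frac{k-2}{2r}U\Big|^2+\int\Big(2h-\frac{k(k-2)}2+O(\eta)-\frac{d-1+k}2\,r^2|f|^2\Big)\frac{c\rho}{r^3}.
\]
Since $0\le k\le\gamma$, we have $2h-\frac12k(k-2)\ge4\gamma^2-3\gamma>2$. By the second estimate in \eqref{radial}, $r|f(r)|\to0$ as $r\to\infty$, uniformly on $\Omega$. So we can fix $\eta$ and $R_0$, independent of $R$, such that the last bracket is at least $1$ for $r\ge R_0$. For $R\ge R_0$, the contribution of $r\le R_0$ to the second integral is bounded on $\Omega$, uniformly in $R$, by \eqref{basic}. Hence \eqref{meanzero} gives
\[
\EE\Big(2(\gamma-2)\int_0^Rr^{\gamma-5}|\Lambda U|^2+\int_{R_0}^Rr^{\gamma-5}\rho\Big)\lesssim1 .
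\]
Letting $R\to\infty$ proves \eqref{decay}. In other words, the function
\begin{equation}\label{dominant}
r^{\gamma-5}\rho+r^{\gamma-3}|U'|^2
\end{equation}
is integrable with respect to $dr\,d\mu$.

\subsection{The Morawetz identity}
Take $c=r^{\gamma-2}\chi(r/R)$. Since $b\rho\lesssim r^{-2}$ on $\Omega$, the integrand of \eqref{mor2} is bounded by a constant times \eqref{dominant}, uniformly in $R$. By \eqref{meanzero} and dominated convergence,
\begin{equation}\label{meanM}
\EE\cM=0 .
\end{equation}

\subsection{The third order identity}
Take $a(r)=\gamma\int_0^r(r')^{\gamma-1}\chi(r'/R)\,dr'$. This weight is admissible, and $a=r^\gamma$ for $r\le R$. Its derivatives satisfy $|a^{(i)}|\lesssim_i r^{\gamma-i}$ uniformly in $R$. Since $\chi$ is nonincreasing, $ra'\le\gamma a$, and so $(ab)'\le0$. Thus \eqref{meanzero} and \eqref{third} give
\begin{equation}\label{trunc}
2\gamma\,\EE\int r^{\gamma-1}\chi(r/R)|q|^2\le\EE\int\varphi_a\nu .
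\end{equation}
Rewrite the right side by \eqref{nuparts}. Uniformly in $R$ and on $\Omega$,
\[
|\varphi_a|\lesssim r^{\gamma-3},\qquad|\varphi_a'|\lesssim r^{\gamma-4}+r^{\gamma-1}b|U||U'|,\qquad|V|+b\rho\lesssim r^{-2}.
\]
So the new integrand is again bounded by a constant times \eqref{dominant}. For $r\le R$, the function $\varphi_a$ is given by \eqref{kappa}. Therefore the right side of \eqref{trunc} tends to $-2\gamma\kappa\,\EE\cN$ as $R\to\infty$. By monotone convergence on the left,
\begin{equation}\label{meanP}
\EE\cP\le-\kappa\,\EE\cN<\infty .
\end{equation}

By \eqref{decay} and \eqref{meanP}, $\cA+\cB+\cP$ is finite $\mu$-almost everywhere, and $\cE$ is $\mu$-integrable. By \eqref{meanM} and \eqref{meanP}, $\EE\cE\le0$. Hence some $f\in\Omega$ satisfies both conclusions of the lemma. Like every element of $\Omega$, it is the limit of a sequence $u(t_n)$. \qed

\section{Proof of Theorem \ref{main1} and Corollary \ref{main2}}\label{secend}

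Assume that $A_c<\infty$. Lemmas \ref{first}, \ref{second} and \ref{cascade} give a global radial solution whose orbit has compact closure $\Omega\subset H^{s_c}\setminus\{0\}$. Lemma \ref{select} gives $f\in\Omega$ with $\cA+\cB+\cP<\infty$ and $\cE(f)\le0$. By Proposition \ref{positive}, $f=0$. This is a contradiction, so $L(A)<\infty$ for every $A$.

If $u$ satisfies \eqref{bounded}, then $\|u\|_{S([0,T])}\le L(A)$ for all $T<T^+$. By Proposition \ref{local}(2), $T^+=\infty$ and $e^{-it\Delta}u(t)$ converges in $\Hc$. This proves Theorem \ref{main1}, and with it Corollary \ref{main2}(1).

A solution as in Corollary \ref{main2}(2) satisfies \eqref{bounded}, so it scatters. By dispersion, $\|u(t)\|_d\to0$. The $L^d$ norm is scale invariant, so every limit point of the rescaled solution as $t\to\infty$ is zero. By precompactness, $\|u(t)\|\to0$. Proposition \ref{local}(3) then gives $u\equiv0$. \qed

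\end{document}
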